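\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}

\newtheorem{cnt}[subsubsection]{$\!\!$}
\newtheorem{subcnt}[subsection]{$\!\!$}
\newenvironment{defi}{\begin{cnt}\rm{\bf Definition.}}{\end{cnt}}
\newenvironment{lemma}{\begin{cnt}{\bf Lemma.}}{\end{cnt}}
\newenvironment{prop}{\begin{cnt}{\bf Proposition.}}{\end{cnt}}
\newenvironment{coro}{\begin{cnt}{\bf Corollary.}}{\end{cnt}}
\newenvironment{theo}{\begin{cnt}{\bf Theorem.}}{\end{cnt}}
\newenvironment{para}[1]{\begin{cnt}{\bf #1.}\rm}{\end{cnt}}
\newenvironment{intro}[1]{\begin{subcnt}{\bf #1.}\rm}{\end{subcnt}}
\newenvironment{proof}{\par\noindent{\bf Proof:}}{\hfill$\square$\par\medskip}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
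\newcommand{\reg}{{\rm reg}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\bG}{\mathbf{G}}

\begin{document}

\begin{center}
{\bf\Large Lang covers of toric varieties and the undecidability

\medskip

of simple connectedness in positive characteristic}

\bigskip

Claude. Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent{\small{\bf Abstract.} Let $p$ be a prime number. To a finite presentation of a group $G$ we attach, by an algorithm, a smooth projective surface $Y$ over $\FF_p$. We prove that the geometric \'etale fundamental group of $Y$ is trivial if $G$ has no nontrivial finite quotient, and that it always has the finite quotients of $G$ among its subquotients. It follows that no algorithm decides whether a smooth projective surface over $\FF_p$ is geometrically simply connected, whether its fundamental group is finite, or whether it carries a nontrivial F-divided vector bundle. The surfaces come from linear sections of a toric compactification of affine space, along whose boundary the wild ramification of Lang torsors can be computed. Along the way we prove a Lefschetz theorem for the regular locus of a normal variety.}

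\tableofcontents

\section{Introduction}

\begin{intro}{Motivation}
Can one tell from the equations of a smooth projective variety whether it is simply connected? For compact manifolds the corresponding problem is undecidable, because every finitely presented group is a fundamental group and triviality of such groups is undecidable; see Poonen's survey \cite{Po14}. The \'etale fundamental group only sees finite quotients, and the matching statement in group theory is due to Bridson and Wilton \cite[Thm.~A]{BW15}: {\em no algorithm decides whether a finitely presented group has a nontrivial finite quotient.} This settles the question for singular projective schemes, since a simplicial complex can be imitated by a union of coordinate subspaces. Over $\mathbb{C}$, Kapovich and Koll\'ar \cite{KK14} realize every finitely presented group by a surface with only normal crossings.

For smooth projective varieties this reasoning breaks down, as their fundamental groups obey strong restrictions. The algorithmic results that we know of for these groups are positive ones. Madore and Orgogozo \cite{MO15} compute \'etale cohomology modulo a prime $\ell$ invertible in the base field, and Kweon and Venkatesh \cite{KV26} compute the abelianized fundamental group. The whole group is topologically finitely presented, by Esnault, Shusterman and Srinivas \cite{ESS22}. On the other hand, Hu and Wu \cite{HW26} recently found smooth complex projective surfaces with infinite topological fundamental group and trivial \'etale fundamental group, so that the vanishing of the latter can be a subtle matter. In this article we answer the question, in the negative, in every positive characteristic.
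\end{intro}

\begin{intro}{Undecidability of simple connectedness}
Fix a prime $p$ and an algebraic closure $k$ of $\FF_p$. For a variety $Y$ over a subfield of $k$, we write $\pi_1(Y)$ for the \'etale fundamental group of $Y_k$. A finite group is {\em involved} in a group $\Pi$ if it is a quotient of a subgroup of a finite quotient of $\Pi$ (a continuous one, when $\Pi$ is profinite).

\bigskip

\noindent{\bf Theorem A.} {\em Let $\sP$ be a property of profinite groups which holds for the trivial group, and fails for every group in which all finite groups are involved. There is no algorithm which, given equations for a smooth, projective, geometrically connected surface $Y$ over $\FF_p$, decides whether $\pi_1(Y)$ has $\sP$. In particular one cannot decide whether $\pi_1(Y)$ is trivial, finite, abelian, prosolvable, or pro-$p$.}

\bigskip

See \ref{proofAC}. Taking products with projective spaces gives the same result in each dimension $\geq 2$, while for curves triviality is read off from the genus. Theorem~A is deduced from the theorem of Bridson and Wilton by means of the following construction.

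\bigskip

\noindent{\bf Theorem B.} {\em There is an algorithm which, given a finite presentation of a group $G$, returns a smooth, projective, geometrically connected surface $Y_G$ over $\FF_p$ such that:
\begin{enumerate}
\item[\rm(1)] if $G$ has no nontrivial finite quotient, then $\pi_1(Y_G)=1$;
\item[\rm(2)] every finite quotient of $G$ is involved in $\pi_1(Y_G)$.
\end{enumerate}}

See Theorem~\ref{main} and \ref{proofB}. Most of the work goes into (1), where all \'etale covers of a variety have to be accounted for. The construction relies on wild ramification, and it says nothing about characteristic~$0$.
\end{intro}

\begin{intro}{F-divided objects}
An {\em F-divided object} on $Y_k$ is an object given together with compatible descents along all powers of the relative Frobenius. For vector bundles, and for objects of Deligne-Mumford stacks, the existence of nonconstant ones is governed by $\pi_1(Y)$. This gives another form of the result.

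\bigskip

\noindent{\bf Theorem C.} {\em There is no algorithm which, given a smooth, projective, geometrically connected surface $Y$ over $\FF_p$, decides whether $Y_k$ carries a nontrivial F-divided vector bundle. Nor is there one which decides whether $Y_k$ carries a nonconstant F-divided object of some quasi-separated Deligne-Mumford stack.}

\bigskip

See \ref{proofAC}.
\end{intro}

\begin{intro}{Lang covers with controlled poles}
We encode $G$ in a directed graph with $n$ vertices, $m$ edges and no directed cycle of length $\leq3$. The product of the elementary matrices attached to the edges is a map $\Aff^m\to\SL_n$, along which we pull back the Lang torsor with group $\SL_n(\FF_q)$. For $q$ large, there is a projective toric compactification of $\Aff^m$ such that, outside codimension~$4$, the ramification at any point involves at most three edges. Three edges cannot detect $G$, so twisting the matrices by a finite quotient of $G$ does not change the ramification. This produces \'etale covers of a three-dimensional linear section of the Lang cover. Conversely, an \'etale cover of a smooth model of that section extends to a cover of $\Aff^m$. The coordinate axes generate its Galois group, and the coordinate subspaces of dimension $2$ and $3$ give enough relations.

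Several ingredients have known sources. Pulling back Lang's isogeny along a product of root subgroups is Nori's way of constructing covers of affine spaces \cite{No94}. Groups defined by the relations among a few root subgroups appear in Ershov and Jaikin-Zapirain \cite{EJ10}, and deducing all Steinberg relations by means of spare indices is in the manner of Krsti\'c and McCool \cite{KM99}. Our polytope resembles the twisted cubes of Grossberg and Karshon \cite{GK94}. The Lefschetz theorem follows Grothendieck's formal method \cite{SGA2}, with a count of formal sections as in Hartshorne \cite{Ha68}.
\end{intro}

\begin{intro}{Overview of the paper and notations}\label{notations}
Section~\ref{sec:regular} contains the Lefschetz theorem and Section~\ref{sec:graph} the group theory; they are independent of each other. In Section~\ref{sec:toric} we construct the toric variety and its covers. The three theorems are proved in Section~\ref{sec:main}.

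A {\em cover} is a finite \'etale morphism. An {\em arc} is a morphism from $\Spec k[[t]]$. The regular locus of $X$ is $X_\reg$, and $[x,y]=xyx^{-1}y^{-1}$. We freely use purity of the branch locus, the birational invariance of $\pi_1$ for smooth proper varieties \cite[X.3]{SGA1}, and the fact that normalization commutes with completion for excellent rings. We also use the connectedness theorem \cite[Thm.~7.1]{Jo83}:
\begin{itemize}
\item[(C)] {\em Under a finite morphism from an irreducible projective variety $X$ to a projective space, the preimage of a linear subspace of codimension $<\dim X$ is connected.}
\end{itemize}
\end{intro}

\section{Covers of regular loci}\label{sec:regular}

In this section $k$ may be any algebraically closed field. In \ref{ss:products} we show that a cover of the regular locus of a product is formally constant along a smooth factor. In \ref{ss:lefschetz} we deduce a Lefschetz theorem for sections that are transverse to the singularities.

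\subsection{Products}\label{ss:products}

\begin{lemma}\label{product}
Let $A$ be a normal complete noetherian local $k$-algebra with residue field $k$, let $U$ be the regular locus of $\Spec A$, and let $R=A[[\ell_1,\dots,\ell_c]]$. Let $\sF$ be a cover of the preimage of $U$ in $\Spec R$. Let $B$ be the normalization of $R$ in $\sF$, and $B_0$ the normalization of $A$ in $\sF|_{\ell=0}$. Then $B\simeq B_0[[\ell_1,\dots,\ell_c]]$ as $R$-algebras.
\end{lemma}

\begin{proof}
Covers lift uniquely to nilpotent thickenings. Hence over $U\times\Spec k[\ell]/(\ell)^r$ the cover $\sF$ is the pullback of $\sF|_{\ell=0}$, compatibly in $r$. The complement of $U$ has codimension $\geq2$, so taking global sections and passing to the limit gives a map of $R$-algebras $B\to B_0[[\ell]]$. It is an isomorphism at the prime $(\ell)$, hence over $\Frac R$. Both sides are finite and torsion-free over $R$, and $B$ is normal, so it is an isomorphism.
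\end{proof}

\begin{lemma}\label{arcs}
Let $V$ be a normal variety, $P$ a smooth connected variety and $\sF$ a cover of $V_\reg\times P$. Let $\gamma$ be an arc of $V$ with generic point in $V_\reg$. For an arc $\alpha$ of $P$, let $\sF_\alpha$ be the pullback of $\sF$ to $\Spec k((t))$ along $(\gamma,\alpha)$. If $\sF_\alpha$ is split for one $\alpha$, it is split for all $\alpha$.
\end{lemma}

\begin{proof}
Let $E=\Spec k[[t]]\times_kP$, a regular scheme, and let $E'$ be its normalization in the pullback of $\sF$ to $\{t\ne0\}$. Assume that $\sF_\alpha$ is split, and let $\ell$ be a system of parameters of $P$ at $\alpha(0)$. By Lemma~\ref{product} at the point $(\gamma(0),\alpha(0))$, the pullback of $\sF$ to $k[[t,\ell]][1/t]$ comes from a cover of $\Spec k((t))$. That cover must be $\sF_\alpha$, so it is split. Thus $E'\to E$ is \'etale over $(0,\alpha(0))$, hence over the generic point of $\{t=0\}$, hence everywhere by purity. Its pullback along any arc is then split.
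\end{proof}

\subsection{Transverse sections}\label{ss:lefschetz}

Let $X$ be a normal irreducible projective variety with a finite morphism to a projective space. Let $\ell_1,\dots,\ell_c$ be linear forms, with $0<c<\dim X$, and let $Y\subset X$ be their scheme of zeros.

\begin{defi}
We say that $Y$ is {\em transverse} if for each closed point $y\in Y$ the surjection $\widehat\cO_{X,y}\to\widehat\cO_{Y,y}$ has a $k$-algebra section for which $\widehat\cO_{X,y}=\widehat\cO_{Y,y}[[\ell_1,\dots,\ell_c]]$, once $\cO(1)$ is trivialized.
\end{defi}

In this case $Y$ is normal of codimension $c$, it is irreducible by (C), and $Y_\reg=Y\cap X_\reg$.

\begin{theo}\label{lefschetz}
If $Y$ is a transverse surface, then $\pi_1(Y_\reg)\to\pi_1(X_\reg)$ is an isomorphism.
\end{theo}

\begin{proof}
Let $X'$ be the normalization of $X$ in a connected cover of $X_\reg$. Then $X'\times_XY$ is connected by (C) and normal by Lemma~\ref{product}, hence irreducible. This proves surjectivity. For injectivity, we must extend to $X_\reg$ any connected Galois cover of $Y_\reg$. Let $Q$ be its group and $Y'$ the normalization of $Y$ in it. Set $m=c+2=\dim X$, and let $\delta$ be the common degree of $X$ and $Y$.

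\medskip

\noindent Step 1. We extend the cover formally. Let $X_r$ be the $r$-th infinitesimal neighbourhood of $Y$. The cover lifts uniquely to the open subscheme of $X_r$ with underlying set $Y_\reg$. Let $\sA_r$ be the direct image on $X_r$ of its algebra; thus $\sA_0$ is the direct image of $\cO_{Y'}$. With $b_r=\binom{r+c-1}{c-1}$ we have exact sequences
\[
0\to\sA_0(-r)^{\oplus b_r}\to\sA_r\to\sA_{r-1}\to0 .
\]
Only surjectivity at a singular point $y$ of $Y$ needs an argument. By flat base change, transversality and uniqueness of liftings, the completion of $\sA_r$ at $y$ is $\widehat\sA_{0,y}[\ell]/(\ell)^{r+1}$, and surjectivity follows.

\medskip

\noindent Step 2. We count formal sections. Let $R'_d=\lim_rH^0(\sA_r(d))$ and $R'=\bigoplus_{d\geq0}R'_d$. A nonzero element of $R'_d$ has a leading term, which is a nonzero form in the $\ell_i$ whose coefficients are sections on the irreducible variety $Y'$. Hence $R'$ is a domain.

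Since $Y'$ is a normal projective surface, $H^0(\sA_0(e))=0$ for $e<0$ and $H^1(\sA_0(e))=0$ for $|e|\gg0$, by Serre vanishing and the lemma of Enriques-Severi-Zariski. So the limit defining $R'_d$ stabilizes, and the exact sequences give
\[
0\leq\sum_rb_r\,h^0(\sA_0(d-r))-\dim R'_d\leq\sum_rb_r\,h^1(\sA_0(d-r))=O(d^{c-1}).
\]
As $h^0(\sA_0(e))\sim|Q|\,\delta e^2/2$, we obtain
\begin{equation}\label{count}
\dim R'_d\sim|Q|\,\delta\,d^m/m!.
\end{equation}

\noindent Step 3. We algebraize. Let $R=\bigoplus_dH^0(X,\cO(d))$. It is contained in $R'^Q$, which is the ring attached in the same way to the trivial cover. By \eqref{count} for that cover, $R$ and $R'^Q$ have the same growth, so they have the same fraction field. A homogeneous element of $R'^Q$ is therefore a rational section of some $\cO(d)$. It is regular at each point of $Y$, because it is so after completion. Every divisor of $X$ meets $Y$, whence $R'^Q=R$.

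It follows that $R'$ is finite over $R$, and that $\Frac R'$ is Galois over $\Frac R$ with group a quotient of $Q$. By \eqref{count} the degree is $|Q|$. The homogeneous fractions of degree $0$ thus form a Galois extension $M$ of $k(X)$ with group $Q$. Let $X'$ be the normalization of $X$ in $M$.

\medskip

\noindent Step 4. We identify $X'$ along $Y$. Let $y$ be a closed point of $Y_\reg$. Expansion at a point of $Y'$ over $y$ embeds $M$ in $\Frac\widehat\cO_{X,y}$. Since $M$ is Galois, $X'\to X$ is \'etale over $y$. Every divisor of $X$ meets $Y$ in dimension $\geq1$, hence meets $Y_\reg$. By purity, $X'$ is \'etale over $X_\reg$.

Finally let $\eta$ be the generic point of $Y$. The field $M$ embeds $Q$-equivariantly in the fraction field of $\lim_r\sA_{r,\eta}$, a regular local ring with residue field $k(Y')$. This gives an equivariant morphism $\Spec k(Y')\to X'$ over $\eta$. Hence $X'$ restricts to the given $Q$-torsor over $\eta$, and so over $Y_\reg$.
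\end{proof}

\section{Elementary matrices along a directed graph}\label{sec:graph}

From now on $K$ is a finite connected flag simplicial complex with fundamental group $G$, and $q$ is a power of $p$. In \ref{ss:graph} we attach to $K$ a directed graph without short cycles. In \ref{ss:relations} we show that, inside a finite group, the Steinberg relations carried by this graph imply all the others if $G$ has no nontrivial finite quotient.

\subsection{The graph}\label{ss:graph}

\begin{para}{Construction}\label{graph}
Let $K_0$ be the vertex set of $K$. Write $\xi\sim\eta$ if $\xi,\eta\in K_0$ are equal or adjacent. Let $\Sigma=\{1,2,4,8\}\subset\ZZ/15$; doubling permutes $\Sigma$ cyclically. The directed graph $\bar D$ has vertex set $\ZZ/15\times K_0$ and edges
\[
(\beta,\xi)\to(\beta+s,\eta)\qquad(s\in\Sigma,\ \xi\sim\eta).
\]
The graph $D$ is obtained by replacing each vertex of $\bar D$ by a set of four vertices, called a {\em class}, and each edge by the sixteen edges from the first class to the second. We write $[i]$ for the class of a vertex $i$, and $n$ and $m$ for the numbers of vertices and edges of $D$. A {\em triangle} $(i,j,l)$ consists of three edges $i\to j$, $j\to l$, $i\to l$.

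The sums of two distinct elements of $\Sigma$ are $3,5,6,9,10,12$, and $-\Sigma=\{7,11,13,14\}$. This gives the first two of the following facts.
\begin{itemize}
\item[(i)] There is no directed cycle of length $\leq3$ in $\bar D$ or in $D$.
\item[(ii)] The triangles of $\bar D$ are the triples $\big((\beta,\xi),(\beta+s,\eta),(\beta+2s,\zeta)\big)$ with $s\in\Sigma$ and $\{\xi,\eta,\zeta\}$ a simplex of $K$, repetitions being allowed. In particular each edge is the side $i\to j$ of some triangle, and the side $i\to l$ of another.
\item[(iii)] Given two edges $B\to C$ and $B\to C'$ of $\bar D$, there is a sequence $C=C_0,\dots,C_r=C'$ such that each $(B,C_\nu,C_{\nu+1})$ is a triangle.
\item[(iv)] Any edge path of $K$ between the images of two vertices of $D$ lifts, after adding stationary steps, to a directed walk of positive length between them. Its intermediate vertices can be chosen outside any given set of three vertices.
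\end{itemize}
For (iii), if $B=(\beta,\xi)$, pass from $(\beta+s,\eta)$ to $(\beta+2s,\xi)$, keep doubling the step, and move to the required vertex of $K$ at the last doubling. For (iv), adjust the first coordinate by steps of size $1$, and use that each class has four elements.
\end{para}

\begin{para}{Labels}\label{labels}
Let $\Gamma$ be a finite quotient of $G$. Choose a cocycle defining it, that is, elements $\gamma_{\xi\eta}\in\Gamma$ for $\xi\sim\eta$ with $\gamma_{\xi\eta}\gamma_{\eta\zeta}=\gamma_{\xi\zeta}$ on simplices. For an edge $e=(i\to j)$ of $D$ over $(\xi,\eta)$ we set
\[
u_e^\Gamma(a)=1+a\,\gamma_{\xi\eta}E_{ij},
\]
an $n\times n$ matrix over the group algebra of $\Gamma$. For $\Gamma=1$ we write $u_e$. Let $H_\Gamma\subset\GL_n(\FF_q[\Gamma])$ be the group generated by the $u_e^\Gamma(\FF_q)$.
\end{para}

\begin{lemma}\label{involved}
We have $H_1=\SL_n(\FF_q)$. The kernel of the augmentation $H_\Gamma\to H_1$ has a subgroup which surjects onto $\Gamma$.
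\end{lemma}

\begin{proof}
Let $i\ne j$ and $\gamma\in\Gamma$. By (iv) there is a walk from $i$ to $j$ which does not return to $i$ and whose labels have product $\gamma$. Iterated commutators along it show that $1+a\gamma E_{ij}\in H_\Gamma$ for all $a\in\FF_q$. This gives the first claim. It also shows that $H_\Gamma$ contains the matrices $\diag(\gamma,\gamma^{-1},1,\dots,1)$, which are products of elementary ones. These lie in the kernel, and the first entry maps the group they generate onto $\Gamma$.
\end{proof}

\subsection{The Steinberg relations}\label{ss:relations}

\begin{prop}\label{steinberg}
Assume that $G$ has no nontrivial finite quotient. Let $Q$ be a finite group generated by the images of homomorphisms $x_{ij}\colon\FF_q\to Q$, one for each edge $i\to j$ of $D$, such that:
\begin{enumerate}
\item[\rm(R1)] $x_{ij}(a)$ commutes with $x_{uv}(b)$ whenever $u\ne j$ and $v\ne i$;
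\item[\rm(R2)] $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ for each triangle $(i,j,l)$.
\end{enumerate}
Then $Q$ is a quotient of $\SL_n(\FF_q)$.
\end{prop}

\begin{proof}
We use the following identity. If $x$ commutes with $z$, and $[y,z]$ commutes with $z$ and with $[x,y]$, then
\begin{equation}\label{assoc}
[x,[y,z]]=[[x,y],z].
\end{equation}
Indeed $x[y,z]x^{-1}=[[x,y]y,z]=[y,z]\,[[x,y],z]$, and the last two factors commute. In the first three steps we fix a vertex $i$ of $D$, and write $B^*=B\setminus\{i\}$ for a class $B$.

\medskip

\noindent Step 1. We transport rows. A {\em row} on $B$ is a family $y=(y_j)_{j\in B^*}$ of homomorphisms $\FF_q\to Q$ such that $y_j$ commutes with $x_{uv}$ for every edge with $u\ne j$ and $v\ne i$. We say that $y$ {\em propagates} along an edge $B\to C$ if there are maps $z_l\colon\FF_q\to Q$ with
\[
[y_j(a),x_{jl}(b)]=z_l(ab)\qquad(j\in B^*,\ l\in C^*,\ a,b\in\FF_q).
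\]
In this case $z$ is a row on $C$. Indeed, given an edge $u\to v$ with $u\ne l$ and $v\ne i$, choose $j\in B\setminus\{i,u,v\}$. Then $x_{uv}$ commutes with $y_j$ and $x_{jl}$, hence with $z_l$. In particular $z_l$ commutes with $x_{jl}$, and this makes the displayed commutator additive in $b$.

Suppose moreover that $(B,C,E)$ is a triangle. For $j\in B^*$, $l\in C^*$, $r\in E^*$, we apply \eqref{assoc} to $y_j(a)$, $x_{jl}(b)$, $x_{lr}(c)$ and find
\[
[y_j(a),x_{jr}(bc)]=[z_l(ab),x_{lr}(c)].
\]
Taking $b=1$ shows that $[y_j(a),x_{jr}(c)]=[z_l(a),x_{lr}(c)]$ is independent of $j$ and $l$. Taking $c=1$ shows that it depends only on the product of its two arguments. So $y$ propagates along $B\to E$ and $z$ along $C\to E$, with the same result.

By (iii), a row which propagates along one edge therefore propagates along all edges leaving its class. By (ii), so do the resulting rows. Let $\sR(B)$ be the finite set of such rows on $B$. We have obtained transport maps $\sR(B)\to\sR(C)$ along the edges of $\bar D$, which commute on triangles.

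\medskip

\noindent Step 2. We show that transport has no monodromy. Let $\sR_\xi=\bigsqcup_\beta\sR(\beta,\xi)$ and let $t_s^{\xi\eta}\colon\sR_\xi\to\sR_\eta$ be the transport with step $s$. On simplices of $K$ we have
\[
t_s^{\eta\zeta}\,t_s^{\xi\eta}=t_{2s}^{\xi\zeta}.
\]
Write $h$ for the maps $t_1^{\xi\xi}$. Using the degenerate simplices we get successively, for $s=1,2,4,8$,
\[
t_s^{\xi\xi}=h^s,\qquad h^{16}=h,\qquad h\,t_1^{\xi\eta}=t_1^{\xi\eta}h,\qquad t_s^{\xi\eta}=h^{s-1}t_1^{\xi\eta},\qquad t_1^{\xi\eta}=h^{15}t_1^{\xi\eta}.
\]
So all transports land in the sets $\sR'_\xi=h(\sR_\xi)$, on which $h^{15}=1$. On these sets the maps $\varphi^{\xi\eta}=h^{-1}t_1^{\xi\eta}$ satisfy $\varphi^{\xi\xi}=1$, and $\varphi^{\eta\zeta}\varphi^{\xi\eta}=\varphi^{\xi\zeta}$ on simplices. They define a finite covering of $K$, which is trivial by the assumption on $G$. Now $t_s^{\xi\eta}=h^s\varphi^{\xi\eta}$, and $h$ commutes with the $\varphi^{\xi\eta}$. Hence on the sets $\sR'_\xi$, transport along a walk of $\bar D$ depends only on its endpoints.

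\medskip

\noindent Step 3. We define $x_{ij}$ for all $j\neq i$. For each edge $[i]\to B$, the family $y^B=(x_{ij})_{j\in B}$ is a row by (R1). For each triangle $([i],B,C)$ it is transported to $y^C$, by (R2). By (ii) these rows lie in the sets $\sR'_\xi$, and by (iii) they are transports of one another. By Step~2 they extend to a family $(y^B)$, indexed by all classes and compatible with all transports. We set $x_{ij}=y^{[j]}_j$. By construction:
\begin{itemize}
\item[(a)] $x_{ij}$ commutes with $x_{uv}$ for each edge $u\to v$ with $u\ne j$ and $v\ne i$;
\item[(b)] $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ for each edge $j\to l$ with $l\ne i$.
\end{itemize}

\noindent Step 4. We remove the restriction to edges in (a) and (b). Let $u\ne v$ be vertices with $u\neq j$ and $v\ne i$. Choose a walk from $u$ to $v$ whose intermediate vertices avoid $i,j,u$. By (b), $x_{uv}(b)$ lies in the group generated by the maps attached to the edges of this walk. By (a), that group commutes with $x_{ij}$.

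Now let $i,j,l$ be distinct, and choose a walk $j,u_1,\dots,u_r=l$ with all $u_\nu\notin\{i,j\}$. We claim that $[x_{ij}(a),x_{ju_\nu}(b)]=x_{iu_\nu}(ab)$ for all $\nu$. For $\nu=1$ this is (b). The induction step is \eqref{assoc} applied to $x_{ij}(a)$, $x_{ju_\nu}(b)$ and $x_{u_\nu u_{\nu+1}}(1)$, together with (b).

Thus the $x_{ij}$ satisfy all the Steinberg relations of type $A_{n-1}$. Over a finite field and for $n\geq3$, these relations present $\SL_n(\FF_q)$, see \cite[\S6, Thm.~9]{St68}.
\end{proof}

\section{Lang covers of a toric variety}\label{sec:toric}

We now number the edges of $D$ from $1$ to $m$; the letters $j,l$ will denote edges. We fix a power $q$ of $p$ with $q>2\cdot5^m+1$. We construct a compactification $T$ of $\Aff^m$ in \ref{ss:cube}, compute the ramification of the Lang covers along its boundary in \ref{ss:lang}, and pass to linear sections in \ref{ss:sections}.

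\subsection{A compactification of affine space}\label{ss:cube}

\begin{para}{The polytope}
Let $\varepsilon=2/(q-1)$, so that $\varepsilon<5^{-m}$. Let $N$ be the $m\times m$ matrix with
\[
N_{jl}=2+\varepsilon\ \ (l>j),\qquad N_{jl}=\varepsilon\ \ (l<j),\qquad N_{jj}=0.
\]
We have $\sum_lN_{jl}5^{-l}<\frac34\,5^{-j}+\frac\varepsilon4<5^{-j}$. Hence $N$ and its principal submatrices $N_J$ have spectral radius $<1$. It follows that
\[
\Delta=\{w\in\RR^m:\ 0\leq w_j\leq1+(Nw)_j\ \text{ for all }j\}
\]
is bounded. The two inequalities with index $j$ are never equalities together. For each $J\subset\{1,\dots,m\}$, the point $w^J$ equal to $(1-N_J)^{-1}(1,\dots,1)$ on $J$ and to $0$ elsewhere lies in $\Delta$. So $\Delta$ is a combinatorial cube with vertices $w^J$. Its inner facet normals are the basis vectors $e_j$ and the vectors
\[
v_j=-e_j+\sum_lN_{jl}\,e_l .
\]
\end{para}

\begin{para}{The variety and its charts}\label{charts}
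Let $T$ be the projective toric variety of $\Delta$, embedded by a suitable multiple $d\Delta$. It is covered by the affine charts $T_J$ attached to the cones
\[
C_J=\langle v_j\ (j\in J),\ e_l\ (l\notin J)\rangle .
\]
We have $T_\emptyset=\Aff^m$, with coordinates $a_1,\dots,a_m$. The {\em pole set} of a point of $T$ is the set of $j$ such that $v_j$ is a ray of the cone of its orbit. A point with pole set $J$ lies in $T_J$. Let $T^\circ$ be the union of the $T_J$ with $|J|\leq3$; its complement has codimension $4$. On the closure of the coordinate subspace $\Aff^J\subset\Aff^m$, all pole sets are contained in $J$.

The vector $(q-1)v_j$ has entry $1-q$ in place $j$, entries $2q$ after it, and entries $2$ before it. Reducing modulo $p$, we see that the $(q-1)v_j$ for $j\in J$ and the $e_l$ for $l\notin J$ span a sublattice of $\ZZ^m$ of index prime to $p$. This basis defines a toric morphism
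\[
\psi_J\colon\Spec k[f_j\ (j\in J),\ \alpha_l\ (l\notin J)]\longrightarrow T_J,
\]
which is the quotient by a finite group of order prime to $p$. The preimage of $\Aff^m$ is the locus where all $f_j\ne0$. For $j\in J$, the function $a_j$ is a Laurent monomial in the variables $f$ alone. We write $P_J$ for the affine space with coordinates $\alpha$.
\end{para}

\begin{lemma}\label{axes}
The union of the closures in $T$ of the $m$ coordinate axes is the zero set of $m-1$ linear forms.
\end{lemma}

\begin{proof}
Let $\chi_J$ be the homogeneous coordinate attached to $dw^J$, and let $\theta_r=\sum_{|J|=r}\chi_J$. An orbit corresponds to a face of $\Delta$, with vertices $w^J$ for $J_0\subset J\subset J_1$. On this orbit the corresponding $\chi_J$ vanish nowhere, and the others vanish identically. So $\theta_r$ vanishes nowhere on it if $r=|J_1|$, and vanishes identically if $r>|J_1|$. The zero set of $\theta_2,\dots,\theta_m$ is therefore the union of the orbits with $|J_1|\leq1$.
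\end{proof}

\subsection{Ramification of the Lang covers}\label{ss:lang}

\begin{para}{The covers}\label{covers}
Let $\Gamma$ be a finite quotient of $G$. Let $\bG_\Gamma$ be the connected algebraic group $A\mapsto\GL_n(A[\Gamma])$ over $\FF_q$, and let $\sigma$ be its $q$-Frobenius. Put
\[
g(a)=u_1^\Gamma(a_1)\cdots u_m^\Gamma(a_m),\qquad\sL_\Gamma=\{(a,h)\in\Aff^m\times\bG_\Gamma:\ \sigma(h)=h\,g(a)\}.
\]
By Lang's theorem, $\sL_\Gamma$ is a left $\bG_\Gamma(\FF_q)$-torsor over $\Aff^m$. Let $L_\Gamma$ be its connected component through $(0,1)$, and $X_\Gamma$ the normalization of $T$ in $L_\Gamma$. The curves $a=(b^q-b)e_j$, $h=u_j^\Gamma(b)$ show that the Galois group of $L_\Gamma$ contains $H_\Gamma$.

For $\Gamma=1$ we write $L$ and $X$. By Lemma~\ref{involved}, $L$ is the locus $\det h=1$, and its group is $H=\SL_n(\FF_q)$. The augmentation gives a finite Galois morphism $X_\Gamma\to X$, whose group contains the kernel of $H_\Gamma\to H$.
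\end{para}

\begin{para}{Local models}
Let $J$ be a set of at most three edges. By \ref{graph}(i), the root groups $u_j$ with $j\in J$ generate a connected unipotent subgroup $U_J\subset\SL_n$. Let $g_J=\prod_{j\in J}u_j(a_j)$, in increasing order. Let $\sL_J$ be the $U_J(\FF_q)$-torsor over $\Aff^m$ defined by $\sigma(h)=h\,g_J$ with $h\in U_J$. It is pulled back from $\Aff^J$. Let $X_J$ be the normalization of $T_J$ in $\sL_J$.

The undirected graph formed by the edges in $J$ is either a forest or underlies a triangle of $D$. In both cases the labels of \ref{labels} form a coboundary on it. So conjugation by a diagonal matrix with entries in $\Gamma$ gives an $\FF_q$-embedding $U_J\subset\bG_\Gamma$ which takes $u_j$ to $u_j^\Gamma$ for all $j\in J$.
\end{para}

\begin{prop}\label{local}
Let $|J|\leq3$. Let $O$ be the henselian local ring of $T_J$ at a closed point and $F$ its fraction field. Then $\sL_\Gamma$ and $\sL_J$ have the same splitting field over $F$.
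\end{prop}

\begin{proof}
We work in $\bG_\Gamma$ and drop the superscript $\Gamma$. Let $h_J$ be a point of $\sL_J$ over its splitting field $F'$. Let $O'$ be the integral closure of $O$ in $F'$, a normal henselian local ring with residue field $k$. We have
\[
g':=h_J\,g\,\sigma(h_J)^{-1}=h_J\,g\,g_J^{-1}h_J^{-1}=\prod_{l\notin J}c_l\,u_l(a_l)\,c_l^{-1},
\qquad c_l=h_J\prod_{j\in J,\ j<l}u_j(a_j).
\]
We claim that $g'\in\bG_\Gamma(O')$. Let $\nu$ be the valuation of a height one prime of $O'$. Extend it to matrices by taking the minimum over their coordinates. The vector $(\nu(a_l))_l$ lies in $C_J$. Let $\lambda_j\geq0$ be its coefficient on $v_j$, and let $\lambda=\sum_{j\in J}\lambda_j$. Then
\[
\nu(a_j)\geq-\lambda_j\quad(j\in J),\qquad\nu(a_l)\geq\varepsilon\lambda+2\sum_{j\in J,\ j<l}\lambda_j\quad(l\notin J).
\]
In particular $\nu(g_J^{\pm1})\geq-\lambda$. The equation $\sigma(h_J)=h_Jg_J$ and its inverse give $q\,\nu(h_J^{\pm1})\geq\nu(h_J^{\pm1})-\lambda$, that is, $\nu(h_J^{\pm1})\geq-\varepsilon\lambda/2$. Therefore
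\[
\nu(c_l)+\nu(a_l)+\nu(c_l^{-1})\geq0 .
\]
Each factor $c_lu_l(a_l)c_l^{-1}$ and its inverse are thus integral at $\nu$, which proves the claim.

Since $O'$ is strictly henselian, there is $h'\in\bG_\Gamma(O')$ with $\sigma(h')=h'g'$. Then $h=h'h_J$ is an $F'$-point of $\sL_\Gamma$. It remains to see that an element $\tau\in\Gal(F'/F)$ which fixes $h$ is trivial. We have $\tau(h_J)=u\,h_J$ with $u\in U_J(\FF_q)$, so $\tau(h')\,u=h'$. As $\tau$ acts trivially on the residue field of $O'$, we get $u=1$.
\end{proof}

\begin{coro}\label{localcor}
{\rm(1)} The morphism $X_\Gamma\to X$ is \'etale over $T^\circ$.

\noindent{\rm(2)} Let $|J|\leq3$. The henselian local rings of $X$ and $X_J$ above a closed point of $T_J$ are isomorphic over $T_J$. In particular, an arc of $T_J$ lifts to $X$ if and only if it lifts to $X_J$.
\end{coro}

\begin{proof}
All the henselian local rings in question are isomorphic to $O'$.
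\end{proof}

\subsection{Linear sections}\label{ss:sections}

Let $S_2\subset S_3\subset T$ be linear sections of dimensions $2$ and $3$, cut out by linear subspaces that are transverse to all torus orbits. They exist by Bertini's theorem. For dimension reasons, $S_3$ is contained in $T^\circ$ and meets every orbit of codimension $\leq3$. Let $Y_r=X\times_TS_r$.

\begin{prop}\label{sections}
The sections $Y_2$ and $Y_3$ of $X$ are transverse. The map $\pi_1(Y_{3,\reg})\to\pi_1(X_\reg)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $s$ be a closed point of $S=S_r$, and let $\ell_1,\dots,\ell_c$ be the local equations of $S$ given by the linear forms. The cone of the orbit of $s$ is spanned by the $v_j$, $j\in J$, and the $e_l$, $l\in I$, for disjoint sets $I,J$ with $|J|\leq3$. Let $\mathbf T$ be the subtorus which scales the coordinates $a_l$ with $l\notin I\cup J$. By the index computation in \ref{charts}, it maps onto the orbit of $s$ by an isogeny of degree prime to $p$.

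By transversality to the orbit, there is a smooth subvariety $P\subset\mathbf T$ through $1$ such that $\tau\mapsto(\ell_i(\tau^{-1}s))_i$ is \'etale at $1$ as a map $P\to\Aff^c$. By the Jacobian criterion, the scheme $\{(\tau,t)\in P\times T:\tau^{-1}t\in S\}$ is \'etale over $T$ at $(1,s)$. In other words the action map $P\times S\to T$ is \'etale at $(1,s)$.

Now $\mathbf T$ fixes the $a_j$ with $j\in J$, so its action lifts to $X_J$. By base change, $P\times(X_J\times_TS)\to X_J$ is \'etale above $(1,s)$. By Corollary~\ref{localcor}(2), for $y\in Y_r$ above $s$ the ring $\widehat\cO_{X,y}$ is a power series ring over $\widehat\cO_{Y_r,y}$ in $c$ variables which generate the ideal $(\ell_1,\dots,\ell_c)$. We may take the $\ell_i$ as variables, so $Y_r$ is transverse.

Dividing by the equations of $Y_3$, we see that $Y_2$ is also transverse in $Y_3$. The last claim follows from Theorem~\ref{lefschetz} applied to $Y_2\subset X$ and to $Y_2\subset Y_3$.
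\end{proof}

\section{The fundamental group of a smooth model}\label{sec:main}

By the resolution theorem for quasi-projective threefolds of Cossart and Piltant \cite{CP09}, there is a smooth projective variety $Z$ with a birational morphism $Z\to Y_3$ which is an isomorphism over $Y_{3,\reg}$. In \ref{ss:galois} we find generators and relations for the Galois groups attached to the covers of $Z$. In \ref{ss:conclusion} we derive the theorems of the introduction.

\subsection{Generators and relations}\label{ss:galois}

\begin{para}{Setting}\label{setting}
Fix a connected cover of $Z$. By Proposition~\ref{sections}, its restriction to $Y_{3,\reg}$ comes from a connected cover of $X_\reg$. Let $M$ be the Galois closure over $k(T)$ of the function field of the latter. Let $Q=\Gal(M/k(T))$, which surjects onto $H$, and let $W$ be the normalization of $T$ in $M$.

The field $M$ is a compositum of conjugates under $H$. Hence $W\to X$ is \'etale over $X_\reg$. Moreover $H$ acts birationally on $Z$, so the restriction of $W$ to $Y_{3,\reg}$ extends to a cover of $Z$. Over $\Aff^m$ the morphism $W\to T$ is a $Q$-torsor, which we denote by $\sF$. We fix a point $w_0\in W$ over $(0,1)\in L$.

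For $|J|\leq3$, the pullback of $\sL_J$ by $\psi_J$ depends only on the variables $f$. Let $V_J$ be the normalization of $\Spec k[f]$ in it. We have a finite morphism $V_J\times P_J\to X_J\to T_J$.
\end{para}

\begin{lemma}\label{extends}
The pullback of $\sF$ extends to a cover of $V_{J,\reg}\times P_J$.
\end{lemma}

\begin{proof}
By purity it is enough to consider a general closed point of each divisor. Its image in $T_J$ is a general point of a divisor, above which $X$ is regular and $W\to X$ is \'etale. In the notation of Proposition~\ref{local} at that point, $\sF$ is split by $F'$. So it splits over the henselization of $V_J\times P_J$.
\end{proof}

The next lemma carries information from the threefold $S_3$, which is in general position, to the coordinate subspaces.

\begin{lemma}\label{tame}
Let $z$ be a $k((t))$-point of $L$ lying over a coordinate subspace of dimension $\leq3$. Then the pullback of $\sF$ along $z$ is tamely ramified.
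\end{lemma}

\begin{proof}
The image of $z$ extends to an arc of $T$. Let $J$ be the pole set of its centre; by \ref{charts} we have $|J|\leq3$. If $J$ is empty there is nothing to prove. After replacing $t$ by a root of order prime to $p$, the arc lifts through $\psi_J$ to an arc $(f(t),\alpha(t))$, with $f_j\ne0$ and $f_j(0)=0$ for all $j\in J$. We show that $\sF$ is now split along it. By Corollary~\ref{localcor}(2) the torsor $\sL_J$ is split along it, so $f(t)$ lifts to an arc $\gamma$ of $V_J$, with generic point in $V_{J,\reg}$.

The threefold $S_3$ meets transversally the orbit whose cone is spanned by the $v_j$, $j\in J$. The torus $\{f=0,\ \prod\alpha_l\ne0\}$ is an \'etale cover of this orbit. Hence $\psi_J^{-1}(S_3)\to\Spec k[f]$ is smooth at some point $(0,\alpha_0)$ of that torus. There is therefore an arc $(f(t),\alpha'(t))$ in $\psi_J^{-1}(S_3)$ centred at $(0,\alpha_0)$, with the same $f(t)$ as before.

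The image of this second arc in $S_3$ has its generic point in the open orbit, and it lifts to $X_J$ by means of $\gamma$. By Corollary~\ref{localcor}(2) it lifts to $Y_3$, with generic point in $Y_{3,\reg}$, and so to $Z$. Since $W$ induces a cover of $Z$, the torsor $\sF$ is split along $(\gamma,\alpha')$. By Lemmas~\ref{extends} and~\ref{arcs} it is split along $(\gamma,\alpha)$.
\end{proof}

\begin{prop}\label{relations}
The group $Q$ is generated by the images of homomorphisms $x_j\colon\FF_q\to Q$, indexed by the edges of $D$, which satisfy the relations {\rm(R1)} and {\rm(R2)} of Proposition~\ref{steinberg}.
\end{prop}

\begin{proof}
We start with the relations. Let $J$ be a single edge, a pair of edges as in (R1), or the three edges of a triangle. Then $U_J$ is $\mathbb G_a$, $\mathbb G_a^2$ or the Heisenberg group, and $g_J\colon\Aff^J\to U_J$ is an isomorphism. So we have a morphism
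\[
\iota_J\colon U_J\to L,\qquad h\mapsto\big(g_J^{-1}(h^{-1}\sigma(h)),\,h\big).
\]
Pull back $W\to X$ to the affine space $U_J$. By Lemma~\ref{tame}, its restriction to any line is tame at infinity, hence split. A connected cover of an affine space stays connected on a general line, by Bertini's irreducibility theorem \cite[Thm.~6.3]{Jo83}. So the pullback is split, and $\iota_J$ has a unique lift $\tilde\iota_J\colon U_J\to W$ with $\tilde\iota_J(1)=w_0$.

Left translation by $u\in U_J(\FF_q)$ does not change the map $U_J\to\Aff^m$. Hence
\[
\tilde\iota_J(uh)=\phi_J(u)\,\tilde\iota_J(h)
\]
for a homomorphism $\phi_J\colon U_J(\FF_q)\to Q$. By uniqueness, $\phi_J$ restricts to $\phi_{\{j\}}$ for each $j\in J$. The maps $x_j(a)=\phi_{\{j\}}(u_j(a))$ therefore satisfy (R1) and (R2).

We pass to generation. The preimage in $W$ of the $j$-th axis is the disjoint union of the distinct $Q$-translates of the curve $\tilde\iota_{\{j\}}(U_{\{j\}})$. This curve meets the fibre over the origin in $x_j(\FF_q)\,w_0$. We claim that the closures of these translates are still disjoint.

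Let $w\in W$ lie over the point at infinity of the axis, which is the fixed point of $T_{\{j\}}$. The curve $V=V_{\{j\}}$ is smooth. It is defined by $b^q-b=f^{1-q}$, so it has a single point $o$ over $f=0$. Let $\widehat O$ be the complete local ring of $V\times P_{\{j\}}$ at $(o,0)$. By Lemma~\ref{extends}, $\sF$ splits over $\widehat O$. After translating by $Q$, this gives a finite surjective $T$-morphism $\Spec\widehat O\to\Spec\widehat\cO_{W,w}$. The preimage of the closure of the axis in $\Spec\widehat O$ is the irreducible curve $\{\alpha=0\}$. Hence its preimage in $W$ has a single branch at $w$, and the claim follows.

Let $Q'\subset Q$ be the subgroup generated by the $x_j(\FF_q)$. The closures of two axes meet only at the origin. By the claim, the connected components of the preimage in $W$ of the union of these closures correspond to the cosets in $Q/Q'$. This preimage is connected by Lemma~\ref{axes} and (C). So $Q'=Q$.
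\end{proof}

\subsection{Proof of the main results}\label{ss:conclusion}

\begin{theo}\label{main}
{\rm(1)} If $G$ has no nontrivial finite quotient, then $\pi_1(Z)=1$.

\noindent{\rm(2)} Every finite quotient of $G$ is involved in $\pi_1(Z)$.
\end{theo}

\begin{proof}
(1) In the setting of \ref{setting}, Propositions~\ref{relations} and~\ref{steinberg} give $|Q|\leq|H|$. Hence $W=X$, and the cover of $Z$ that we started from has degree one.

\smallskip

\noindent(2) Let $\Gamma$ be a finite quotient of $G$. Since $S_3\subset T^\circ$, Corollary~\ref{localcor}(1) shows that $X_\Gamma\times_TS_3\to Y_3$ is a cover, and a torsor under $\Gal(X_\Gamma/X)$. It is connected by (C), hence irreducible because $Y_3$ is normal. Its pullback to $Z$ is then connected, so $\Gal(X_\Gamma/X)$ is a quotient of $\pi_1(Z)$. By \ref{covers} and Lemma~\ref{involved}, this group has a subgroup which surjects onto $\Gamma$.
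\end{proof}

\begin{para}{Proof of Theorem B}\label{proofB}
We must make the construction effective, and pass to a surface over $\FF_p$.

Given a presentation of $G$, triangulate its presentation complex and take the barycentric subdivision. This is a flag complex $K$. From it we compute $D$, $q$, and equations for $T$ and $L$. We find $S_2\subset S_3$ by running through the linear subspaces defined over finite fields, since transversality to the finitely many orbits is tested by the Jacobian criterion. We now have equations for the dense open subset $L\times_TS_3$ of $Y_3$.

Next we run through all projective schemes over finite fields, together with pairs of rational maps to and from $L\times_TS_3$. We stop when the scheme is smooth and geometrically connected and the two maps are mutually inverse. These conditions are decidable by elimination theory, and the search ends because $Z$ exists. We obtain a smooth projective variety $Z'$ over some $\FF_{p^r}$, with $\pi_1(Z')\simeq\pi_1(Z)$.

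The Weil restriction of $Z'$ to $\FF_p$ is computed by Galois descent from the Segre embedding of the product of the $r$ conjugates of $Z'$. It is smooth, projective and geometrically connected. By the K\"unneth formula \cite[X.1.7]{SGA1}, its geometric fundamental group is $\pi_1(Z)^r$.

Finally, a smooth projective variety over $\FF_p$ has a smooth hypersurface section over $\FF_p$, by Poonen's Bertini theorem \cite{Po04}, and one is found by search. If the variety has dimension $\geq3$, such a section is geometrically connected with the same geometric fundamental group \cite[XII.3.5]{SGA2}. Repeating this, we reach a surface $Y_G$ over $\FF_p$ with $\pi_1(Y_G)\simeq\pi_1(Z)^r$. Theorem~\ref{main} gives the two assertions. \hfill$\square$
\end{para}

\begin{para}{Proof of Theorems A and C}\label{proofAC}
Given a finite presentation of $G$, let $Y$ be the surface attached by Theorem~B to the free product $G*G*G$. If $G$ has no nontrivial finite quotient, neither has this product, and $\pi_1(Y)=1$.

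Suppose that $G$ has a nontrivial finite quotient $\Gamma$. The group $\Gamma*\Gamma*\Gamma$ has free subgroups of finite index and arbitrarily large rank. So every finite group is a quotient of one of its subgroups of finite index. Dividing by the normal core of the kernel, we see that every finite group is involved in a finite quotient of $G*G*G$, and therefore in $\pi_1(Y)$.

Thus $\pi_1(Y)$ has $\sP$ if and only if $G$ has no nontrivial finite quotient. The latter condition is undecidable by \cite[Thm.~A]{BW15}, and Theorem~A follows.

For Theorem~C, it is enough to see that each of its two conditions is equivalent to $\pi_1(Y)\ne1$. If $\pi_1(Y)=1$, every F-divided vector bundle on $Y_k$ is trivial by the theorem of Esnault and Mehta \cite{EM10}. By Huang, Orecchia and Romagny \cite[Thm.~A]{HOR19}, the F-divided objects on $Y_k$ of a quasi-separated Deligne-Mumford stack are the morphisms to that stack from the \'etale fundamental pro-groupoid of $Y_k$. They are therefore constant if $\pi_1(Y)=1$. Conversely, a connected Galois cover with group $\Gamma\ne1$ descends uniquely along all powers of Frobenius. It gives a nonconstant F-divided object of $B\Gamma$ and, through the regular representation, a nontrivial F-divided vector bundle \cite[\S1]{Gi75}. \hfill$\square$
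\end{para}

\begin{thebibliography}{HOR19}

\bibitem[BW15]{BW15} M.~R.~Bridson, H.~Wilton, {\em The triviality problem for profinite completions}, Invent. Math. 202 (2015).

\bibitem[CP09]{CP09} V.~Cossart, O.~Piltant, {\em Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).

\bibitem[EJ10]{EJ10} M.~Ershov, A.~Jaikin-Zapirain, {\em Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem[EM10]{EM10} H.~Esnault, V.~Mehta, {\em Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. 181 (2010).

\bibitem[ESS22]{ESS22} H.~Esnault, M.~Shusterman, V.~Srinivas, {\em Finite presentation of the tame fundamental group}, Selecta Math. 28 (2022).

\bibitem[Gi75]{Gi75} D.~Gieseker, {\em Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).

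\bibitem[GK94]{GK94} M.~Grossberg, Y.~Karshon, {\em Bott towers, complete integrability, and the extended character of representations}, Duke Math. J. 76 (1994).

\bibitem[Ha68]{Ha68} R.~Hartshorne, {\em Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem[HOR19]{HOR19} Y.~Huang, G.~Orecchia, M.~Romagny, {\em Unramified F-divided objects and the \'etale fundamental pro-groupoid in positive characteristic}, arXiv:1906.05072.

\bibitem[HW26]{HW26} W.~Hu, P.~Wu, {\em Projective surfaces with infinite fundamental group and trivial profinite completion}, arXiv:2611.17847.

\bibitem[Jo83]{Jo83} J.-P.~Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Progress in Math. 42, Birkh\"auser, 1983.

\bibitem[KK14]{KK14} M.~Kapovich, J.~Koll\'ar, {\em Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014).

\bibitem[KM99]{KM99} S.~Krsti\'c, J.~McCool, {\em Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).

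\bibitem[KV26]{KV26} H.~J.~Kweon, M.~Venkatesh, {\em Computing Picard schemes}, arXiv:2601.16505.

\bibitem[MO15]{MO15} D.~Madore, F.~Orgogozo, {\em Calculabilit\'e de la cohomologie \'etale modulo $\ell$}, Algebra Number Theory 9 (2015).

\bibitem[No94]{No94} M.~V.~Nori, {\em Unramified coverings of the affine line in positive characteristic}, in Algebraic geometry and its applications, Springer, 1994.

\bibitem[Po04]{Po04} B.~Poonen, {\em Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem[Po14]{Po14} B.~Poonen, {\em Undecidable problems: a sampler}, in Interpreting G\"odel, Cambridge Univ. Press, 2014.

\bibitem[SGA1]{SGA1} A.~Grothendieck, {\em Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA2]{SGA2} A.~Grothendieck, {\em Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

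\bibitem[St68]{St68} R.~Steinberg, {\em Lectures on Chevalley groups}, Yale University, 1968.

\end{thebibliography}

\end{document}
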